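\documentclass[11pt, letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\setlist[enumerate]{nosep,topsep=0.3em,label=(\roman*)}
\setlist[itemize]{nosep,topsep=0.3em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\norm}[1]{\lVert #1\rVert_\infty}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\suf}{suf}

\title{Unsplittable Cost Flows with Logarithmic Additive Error}
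\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Swamy, Traub, Vargas Koch, and Zenklusen showed that, assuming a conjecture of Morell and Skutella, every fractional single-source flow in an acyclic network can be made unsplittable without increasing its cost, while changing each arc load by at most twice the maximum demand $d_{\max}$.
That conjecture has since been disproved. The unconditional guarantees available for general networks allow errors that grow polynomially with the load or the number of terminals.

We prove an unconditional bound of $O(\log k)\cdot d_{\max}$, where $k$ is the number of terminals.
It holds in every acyclic network, limits both increases and decreases of the load, preserves the cost, and is attained by a deterministic polynomial-time algorithm.
We also prove a bound of $O(\log^3(2+X))\cdot d_{\max}$ when all fractional loads are at most $X d_{\max}$. This bound depends neither on $k$ nor on the size of the network.
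The main step is an elementary procedure that routes a constant fraction of the terminals at constant error.
Whether $O(d_{\max})$ is achievable remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

A network flow may spread the demand of one destination over many paths.
When each demand has to travel in one piece, the natural approach is to compute such a fractional flow first and to round it afterwards.
This paper is about how much the arc loads must change in the process if the cost is not allowed to go up.

We work with the single-source unsplittable flow problem (SSUF) of Kleinberg~\cite{Kle96}.
An \emph{SSUF network} $G=(V,A,s,T,d)$ consists of a directed graph $(V,A)$, a source $s\in V$, a set $T\subseteq V\setminus\{s\}$ of $k\geq 1$ terminals, and demands $d\in\R^T_{>0}$ with maximum $d_{\max}$.
Let $Q_G\subseteq\R^A_{\geq 0}$ be the set of fractional flows from $s$ that deliver $d_t$ units to each $t\in T$.
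An \emph{unsplittable flow} $\cP=(P_t)_{t\in T}$ selects one $s$-$t$ path per terminal, and its load vector is
\[
 f^{\cP}\coloneqq\sum_{t\in T}d_t\,\chi^{P_t}\in Q_G,
\]
where $\chi^P\in\{0,1\}^A$ is the incidence vector of $P$.
If there are no costs and only increases of the load matter, a classical theorem settles the question.

\begin{theorem}[Dinitz, Garg, and Goemans~\cite{DGG99}]
For every SSUF network $G$ and every $x\in Q_G$, an unsplittable flow $\cP$ with $f^{\cP}(a)\leq x(a)+d_{\max}$ for all $a\in A$ can be found in polynomial time.
\end{theorem}

Two strengthenings were conjectured.
Goemans (see~\cite{Sku02}) proposed that one can also achieve $c^Tf^{\cP}\leq c^Tx$ for given nonnegative costs $c$.
Morell and Skutella~\cite{MS22} proposed that, in acyclic networks, one can also achieve $f^{\cP}(a)\geq x(a)-d_{\max}$.
Swamy, Traub, Vargas Koch, and Zenklusen~\cite{STVZ26} linked the two. Their main theorem says that the algorithmic form of the Morell--Skutella conjecture implies the following statement with $\alpha=2$.

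\begin{conjecture}\label{conj:weak}
There is a constant $\alpha$ such that, for every acyclic SSUF network $G$, costs $c\in\R^A_{\geq0}$, and $x\in Q_G$, one can find in polynomial time an unsplittable flow $\cP$ with $c^Tf^{\cP}\leq c^Tx$ and $\norm{f^{\cP}-x}\leq\alpha\, d_{\max}$.
\end{conjecture}

Both original conjectures were refuted in 2026: that of Goemans by Rybin~\cite{Ryb26} (see~\cite{RHQ26} for a formal verification), and that of Morell and Skutella by B\'erczi, Liu, Reis, and Tarnawski~\cite{BLRT26}.
The hypothesis of the main theorem of~\cite{STVZ26} is therefore false.
Its proof remains useful, because it turns any two-sided error bound into a cost-preserving one that is twice as large.

What has been missing is a good two-sided bound to start from.
For general networks, Skutella~\cite{Sku02} preserves the cost with $f^{\cP}\leq 2x+d_{\max}$, and Morell and Skutella~\cite{MS22} obtain $x/2-d_{\max}\leq f^{\cP}\leq 2x+d_{\max}$.
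Grouping the demands more finely trades the factor $2$ for an additive error of order $\sqrt{1+X}\cdot d_{\max}$, where
\[
 X\coloneqq\norm{x}/d_{\max}\leq k.
\]
We are not aware of an earlier bound that is polylogarithmic in $k$, in $X$, or in the size of the network, either for the cost version or for the two-sided version.
Our main result is such a bound. All logarithms are to base~$2$.

\begin{theorem}\label{thm:main}
Let $G$ be an acyclic SSUF network with $k$ terminals, let $c\in\R^A$, and let $x\in Q_G$.
There is a deterministic polynomial-time algorithm that computes an unsplittable flow $\cP$ with
\begin{itemize}
\item $c^Tf^{\cP}\leq c^Tx$, and
\item $|f^{\cP}(a)-x(a)|\leq 100\log(2k)\cdot d_{\max}\quad\forall a\in A$.
\end{itemize}
\end{theorem}

So Conjecture~\ref{conj:weak} holds, with no hypothesis, up to a factor $O(\log k)$.
We have not optimized the constant.
Our second result removes the dependence on $k$ altogether, in favor of a polylogarithmic dependence on the largest load.

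\begin{theorem}\label{thm:load}
In the setting of Theorem~\ref{thm:main}, let $X=\norm{x}/d_{\max}$.
There is a deterministic polynomial-time algorithm that computes an unsplittable flow $\cP$ with
\begin{itemize}
\item $c^Tf^{\cP}\leq c^Tx$, and
\item $|f^{\cP}(a)-x(a)|\leq O\bigl(\log^3(2+X)\bigr)\cdot d_{\max}\quad\forall a\in A$.
\end{itemize}
\end{theorem}

If $c\geq0$, the cost bounds and the upper bounds on the loads extend to networks with cycles: cancel the flow on directed cycles and work in the support of what is left.
For example, if all arcs have capacity $Xd_{\max}$ with $X\geq2$, we match the optimal fractional cost with congestion $1+O(\log^3X/X)$, however many terminals there are.
As the costs in both theorems are arbitrary, we also obtain a rounding that is exact in expectation.

\begin{corollary}\label{cor:convex}
In an acyclic SSUF network, every $x\in Q_G$ is a convex combination of load vectors $f^{\cP}$ of unsplittable flows with $\norm{f^{\cP}-x}=O\bigl(\min\{\log(2k),\log^3(2+X)\}\bigr)\cdot d_{\max}$.
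\end{corollary}

We prove Theorem~\ref{thm:main} by iterated partial rounding.
The obstacle to this approach is that there are $k$ terminals but arbitrarily many arcs, and the paths of a flow decomposition can cross in arbitrary patterns.
We get around it by cutting all paths at no more than $k/2$ vertices besides $s$, which we call \emph{hubs}.
After the hubs, every arc carries only $O(d_{\max})$ flow, so the paths may be reweighted freely.
Before the hubs, nothing has to change as long as each hub keeps its total.
This leaves $k$ variables and only $k/2$ constraints.

\subsection{Further related work}

Constant errors are known in special cases.
For demands that divide one another, see~\cite{Sku02,MS22}; for series-parallel digraphs, see Majthoub Almoghrabi, Skutella, and Warode~\cite{MSW25}.
Traub, Vargas Koch, and Zenklusen~\cite{TVZ26} proved Conjecture~\ref{conj:weak} with $\alpha=2$ for planar networks, and they also treat bounded genus.
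The mechanism behind Rybin's example is studied in~\cite{Afr26,GXLL26}.

The two-sided problem contains the weighted carpool problem (see~\cite{BLRT26}), which is related to flow-time scheduling and to the prefix Beck--Fiala conjecture~\cite{BRS22}.
For that special case, Banaszczyk's bound on prefix sums~\cite{Ban12} gives error $O(\sqrt{\log k})\cdot d_{\max}$, which is better than Theorem~\ref{thm:main}; a constant bound is listed as open in~\cite{BLRT26}.

Several of our ingredients have a history.
Splitting demands into geometric classes and using integral flows within a class goes back to Kolliopoulos and Stein~\cite{KS02} and Skutella~\cite{Sku02}.
Hubs are in the spirit of the grouping of terminals in~\cite{Kle96,CKS04}, and of the way terminals move towards the source in~\cite{DGG99}.
Fixing a constant fraction of the variables per round by linear algebra is the method Bohus~\cite{Boh90} used for the discrepancy of permutations. B\'erczi et al.~\cite{BLRT26} use iterated partial coloring of this kind for an $O(\log n)$ bound on prefix-constrained matroid bases.
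Finally, our passage from error bounds to cost guarantees is that of~\cite{STVZ26}, which builds on Linhares and Swamy~\cite{LS18}.

\subsection{Organization of the paper}

Section~\ref{sec:approach} develops the partial rounding procedure for demands that are within a factor of two of each other.
Section~\ref{sec:uniform} gives a variant that makes progress on all heavily loaded arcs simultaneously; it is needed only for the bounds in terms of $X$.
In Section~\ref{sec:applications} we iterate these procedures, add costs, and prove the results stated above.

\section{Our approach}\label{sec:approach}

From now on, $(V,A)$ is acyclic.
Paths are directed and may consist of a single vertex, and families of paths may contain repetitions.
Inequalities between vectors, or between a vector and a number, are meant coordinatewise.
Running times refer to rational input; the existence statements hold for real input as well.

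For $b\in\R_{\geq0}^{V\setminus\{s\}}$, a \emph{$b$-flow} is a vector $z\in\R^A_{\geq0}$ whose net inflow at every $v\neq s$ is $b(v)$.
For $U\subseteq T$, let $d_U$ be the vector that equals $d$ on $U$ and zero elsewhere. Thus $Q_G$ is the set of $d_T$-flows.
We use two textbook facts (see~\cite{AMO93}), both of which are algorithmic.
\begin{itemize}
\item \emph{Decomposition.} A $b$-flow is a positive combination of at most $|A|$ paths starting at $s$, where the paths ending at $v\neq s$ have total weight $b(v)$. If the flow is integral, it is a sum of paths of weight one.
\item \emph{Integrality.} If $z$ is a $b$-flow and all entries of $b$ are integer multiples of $\gamma>0$, then there is a $b$-flow $z'$ with $\norm{z'-z}\leq\gamma$ all of whose entries are integer multiples of $\gamma$.
\end{itemize}

Throughout this section we fix a nonempty set $U\subseteq T$ and a $d_U$-flow $x$, and we assume
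\[
 \tfrac12<d_t\leq1\qquad\forall t\in U.
\]
Our aim is to route some of the terminals and to leave a fractional flow for the others.

\begin{definition}[partial rounding]
A \emph{partial rounding of $x$ with error $E$} consists of a set $S\subseteq U$, $s$-$t$ paths $\cP=(P_t)_{t\in S}$, and a $d_{U\setminus S}$-flow $x'$, the \emph{remainder}, such that
\[
 \norm{f^{\cP}+x'-x}\leq E,\qquad\text{where } f^{\cP}=\sum_{t\in S}d_t\chi^{P_t}.
\]
We say that it \emph{routes} $S$.
\end{definition}

\begin{theorem}\label{thm:partial}
One can compute in polynomial time a partial rounding of $x$ with error $7/2$ that routes at least $|U|/10$ terminals.
\end{theorem}

The proof has three ingredients.
The first gives each terminal one path that carries at least half of its demand.
Put $r_t\coloneqq d_t-\frac12\in(0,\frac12]$.

\begin{lemma}\label{lem:main-paths}
One can compute in polynomial time, for each $t\in U$, an $s$-$t$ path $M_t$ and an $s$-$t$ flow $y^t$ of value $r_t$ such that $m\coloneqq\frac12\sum_t\chi^{M_t}$ and $y\coloneqq\sum_ty^t$ satisfy
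\[
 \norm{m+y-x}\leq\tfrac12,\qquad \tfrac12x-\tfrac12\leq m\leq x+\tfrac12,\qquad y\leq x.
\]
\end{lemma}
\begin{proof}
Decompose $x=\sum_tx^t$, where $x^t$ is an $s$-$t$ flow of value $d_t$.
The flow $g\coloneqq\sum_tx^t/(2d_t)$ delivers $\frac12$ to each terminal in $U$ and satisfies $x/2\leq g\leq x$.
Let $y^t\coloneqq(1-\frac1{2d_t})x^t$, so that $x=g+y$.
Integrality with $\gamma=\frac12$ turns $g$ into a half-integral flow $m$ with $\norm{m-g}\leq\frac12$. Decomposing $2m$ gives the paths $M_t$.
\end{proof}

We call $M_t$ the \emph{main path} of $t$, and the paths in a decomposition of $y^t$ its \emph{side paths}.
Let $\cR$ be the family of all main and side paths, with weights $w$; in particular $w(M_t)=\frac12$.
For $\lambda\in[-1,1]^U$, define new weights by
\begin{equation}\label{eq:weights}
 w^\lambda(M_t)\coloneqq\tfrac12+\lambda_tr_t,\qquad
 w^\lambda(R)\coloneqq(1-\lambda_t)\,w(R)\quad\text{for each side path $R$ of $t$}.
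\end{equation}
The paths of $t$ still have total weight $d_t$.
The difference $w^\lambda-w$ is linear in $\lambda$, and
\begin{equation}\label{eq:bounded}
 |w^\lambda(R)-w(R)|\leq w(R)\qquad\forall R\in\cR.
\end{equation}
We call $t$ \emph{good} if $\lambda_t=1$, in which case $w^\lambda(M_t)=d_t$.

The second ingredient is the choice of hubs.
Given a vertex $h(R)$ on a path $R$, we write $\pre(R)$ for the part of $R$ up to $h(R)$ and $\suf(R)$ for the part from $h(R)$ on.

\begin{lemma}\label{lem:hubs}
Given a family of positively weighted paths starting at $s$ and a threshold $q>0$, one can choose in polynomial time a vertex $h(R)$ on each path $R$, its \emph{hub}, such that
\begin{enumerate}
\item\label{it:heavy} for each $v\neq s$ that is chosen at least once, the paths with $h(R)=v$ have total weight at least $q$;
\item\label{it:light} for each $a\in A$, the paths with $a\in\suf(R)$ have total weight less than $q$.
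\end{enumerate}
\end{lemma}
\begin{proof}
Scan the vertices in reverse topological order.
At $v$, consider the paths through $v$ that have no hub yet.
If their total weight is at least $q$, or if $v=s$, make $v$ the hub of all of them.
Every path gets a hub, and \ref{it:heavy} holds.
If $(u,v)\in\suf(R)$, then $R$ passes through $v$ and has no hub just after $v$ is scanned.
At that moment, such paths have total weight less than $q$.
\end{proof}

The third ingredient connects terminals from their hubs back to the source.
Since demands are at most one, a path of weight one has room for any terminal, and the unused room simply stays in the remainder.

\begin{lemma}\label{lem:connect}
Let $\bar x=z+\tau$ be a $d_U$-flow, where $z$ is a $b$-flow and $\tau\geq0$.
Let $S\subseteq U$, and for $t\in S$ let $L_t$ be a path from some vertex $h_t$ to $t$.
Suppose that
\[
 \sum_{t\in S}d_t\chi^{L_t}\leq\tau\qquad\text{and}\qquad
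 n_v\coloneqq|\{t\in S\colon h_t=v\}|\leq b(v)\quad\forall v\neq s.
\]
Then one can compute in polynomial time a partial rounding of $\bar x$ with error $1$ that routes $S$.
If moreover $n_v\geq\beta\, b(v)$ for all $v\neq s$, then its paths satisfy $f^{\cP}\geq(\beta z-1)/2$.
\end{lemma}
\begin{proof}
Decompose $z=\sum_{v\colon b(v)>0}z^v$, where $z^v$ is an $s$-$v$ flow of value $b(v)$, and let $z_1\coloneqq\sum_v\frac{n_v}{b(v)}z^v\leq z$.
This flow delivers the integer $n_v$ to each $v\neq s$.
By integrality, there is an integral flow $\zeta$ with the same deliveries and $\norm{\zeta-z_1}\leq1$.
Decomposing it gives $\zeta=\sum_{t\in S}\chi^{K_t}$ for $s$-$h_t$ paths $K_t$, where $K_t$ is trivial if $h_t=s$.
Let $P_t$ be $K_t$ followed by $L_t$; this is a path because the graph is acyclic.
As $\frac12<d_t\leq1$, we have
\[
 \zeta/2\leq f^{\cP}\leq\zeta+\tau.
\]
The vector $\tilde x\coloneqq(z-z_1)+\zeta+\tau$ is a $d_U$-flow with $\norm{\tilde x-\bar x}\leq1$ and $\tilde x\geq f^{\cP}$.
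Hence $x'\coloneqq\tilde x-f^{\cP}$ is a $d_{U\setminus S}$-flow, and we take it as the remainder.
Under the additional assumption, $z_1\geq\beta z$, and so $f^{\cP}\geq\zeta/2\geq(\beta z-1)/2$.
\end{proof}

Algorithm~\ref{alg:partial} puts the ingredients together.

\begin{algorithm}[ht]
\caption{Routing a tenth of the terminals.}\label{alg:partial}
Compute the family $\cR$ of main and side paths, with weights $w$ (Lemma~\ref{lem:main-paths}).

Choose hubs for $\cR$ with threshold $2$ (Lemma~\ref{lem:hubs}). Let $H$ be the set of hubs other than $s$, and let $\cR_v\coloneqq\{R\in\cR\colon h(R)=v\}$.

Compute a vertex $\lambda$ of $\Lambda\coloneqq\{\lambda\in[-1,1]^U\colon w^\lambda(\cR_v)=w(\cR_v)\ \forall v\in H\}$. If more of its entries equal $-1$ than $1$, replace $\lambda$ by $-\lambda$.

Let $S$ contain all good terminals $t$ with $h(M_t)=s$ and, for each $v\in H$, as many good terminals with $h(M_t)=v$ as possible, but at most $\lfloor w(\cR_v)\rfloor$.

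Route $S$ by Lemma~\ref{lem:connect}, with $z=\sum_Rw(R)\chi^{\pre(R)}$, $\tau=\sum_Rw^\lambda(R)\chi^{\suf(R)}$, and $L_t=\suf(M_t)$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
We first check that Lemma~\ref{lem:connect} applies in the last line of Algorithm~\ref{alg:partial}.
The polytope $\Lambda$ contains the origin and is symmetric about it, so the final $\lambda$ lies in $\Lambda$.
The vector $z$ is a $b$-flow for $b(v)\coloneqq w(\cR_v)$.
At each $v\in H$, the suffixes starting at $v$ have total weight $w^\lambda(\cR_v)=b(v)$.
The suffixes ending at $t\in U$ have total weight $d_t$.
Thus $\bar x\coloneqq z+\tau$ is a $d_U$-flow.
All terminals in $S$ are good, which gives $\sum_{t\in S}d_t\chi^{L_t}\leq\tau$, and $n_v\leq b(v)$ holds by the choice of $S$.

For the error, \eqref{eq:bounded} and Lemma~\ref{lem:hubs}\,\ref{it:light} give
\[
 |\bar x(a)-m(a)-y(a)|\leq\sum_{R\colon a\in\suf(R)}|w^\lambda(R)-w(R)|<2\qquad\forall a\in A.
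\]
Lemmas~\ref{lem:main-paths} and~\ref{lem:connect} add $\frac12$ and $1$, respectively, for a total of $\frac72$.

It remains to bound $|S|$.
Since $w(\cR)\leq|U|$, Lemma~\ref{lem:hubs}\,\ref{it:heavy} implies $|H|\leq|U|/2$.
A vertex of $\Lambda$ has at least $|U|-|H|\geq|U|/2$ entries in $\{-1,1\}$, so at least $|U|/4$ terminals are good.
Let $v\in H$, and let $g_v$ be the number of good terminals with $h(M_t)=v$.
Each of them contributes more than $\frac12$ to $w^\lambda(\cR_v)=b(v)$, so $g_v<2b(v)$.
Because $b(v)\geq2$, this yields
\[
 g_v\leq2\lfloor b(v)\rfloor+1\leq\tfrac52\lfloor b(v)\rfloor.
\]
Hence $S$ contains at least $\frac25$ of the good terminals at every hub, and $|S|\geq\frac25\cdot\frac{|U|}4=\frac{|U|}{10}$.
\end{proof}

\subsection{Obtaining progress on every arc}\label{sec:uniform}

Algorithm~\ref{alg:partial} gives no control over where the routed terminals are, so the load of the remainder on a given arc need not drop.
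At the price of a larger error, we can make it drop on all heavily loaded arcs.

\begin{theorem}\label{thm:uniform}
Let $\ell\geq1$ be an integer with $\norm{x}\leq2^\ell$.
One can compute, in time polynomial in the input size and $\ell$, a partial rounding of $x$ with error $26\ell^2$ whose remainder satisfies
\[
 x'\leq\tfrac{15}{16}\,x+29\ell^2.
\]
\end{theorem}

To have good terminals at every hub, we choose $\lambda\in\{-1,1\}^U$ by the Beck--Fiala theorem, in its standard matrix form.

\begin{theorem}[Beck and Fiala~\cite{BF81}]\label{thm:BF}
Given a matrix $\Gamma$ with $n$ columns, each of $\ell_1$-norm at most $\Delta$, one can find in polynomial time $\lambda\in\{-1,1\}^n$ with $\norm{\Gamma\lambda}\leq2\Delta$.
\end{theorem}

The hub totals are then no longer preserved exactly, and their errors could add up on the way to $s$.
The next lemma prevents this.
It spreads the error of a hub proportionally over the paths of that hub, and repeats this along a hierarchy of hubs with doubling thresholds.

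\begin{lemma}\label{lem:spread}
Let $\cR$ be a family of paths starting at $s$ with positive weights $w$, and suppose that $z\coloneqq\sum_Rw(R)\chi^R$ satisfies $\norm{z}\leq2^{\ell+1}$.
One can compute a matrix $\Gamma$, with columns indexed by $\cR$ and each of $\ell_1$-norm at most $\ell$, that has the following property.
Given $\delta\in\R^{\cR}$ with $|\delta(R)|\leq w(R)$ for all $R$ and $\norm{\Gamma\delta}\leq B$, one can compute a $b$-flow $z'$ with
\[
 b(v)=\sum_{R\text{ ends at }v}\bigl(w(R)+\delta(R)\bigr)\quad\forall v\neq s,\qquad\text{and}\qquad\norm{z'-z}\leq2+2\ell B.
\]
Both computations take time polynomial in the input size and $\ell$.
\end{lemma}
\begin{proof}
For $R\in\cR$, let $R_0\coloneqq R$.
For $j=1,\dots,\ell$, apply Lemma~\ref{lem:hubs} with threshold $2^j$ to the paths $R_{j-1}$ with weights $w(R)$, and set
\[
 R_j\coloneqq\pre(R_{j-1}),\qquad I_j(R)\coloneqq\suf(R_{j-1}).
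\]
Thus $R$ is the concatenation of $R_\ell,I_\ell(R),\dots,I_1(R)$.
Partition $\cR$ into \emph{level-$j$ classes} according to the last vertex of $R_j$.
Starting from $\delta_0\coloneqq\delta$, define
\[
 \delta_j(R)\coloneqq\frac{w(R)}{w(\cK)}\,\delta_{j-1}(\cK),\qquad\text{where $\cK$ is the level-$j$ class of $R$}.
\]
Each $\delta_j$ is linear in $\delta$, and $\lVert\delta_j\rVert_1\leq\lVert\delta_{j-1}\rVert_1$.
Let $\Gamma$ have one row for each $j\in\{1,\dots,\ell\}$ and each level-$j$ class $\cK$, given by $(\Gamma\delta)_{j,\cK}\coloneqq\delta_{j-1}(\cK)$.
Then $\lVert\Gamma\delta\rVert_1\leq\ell\lVert\delta\rVert_1$ for every $\delta$, which is the claimed bound on the columns.

Now let $\delta$ be as in the statement, and set
\[
 z'\coloneqq\sum_{R\in\cR}\Bigl(\bigl(w(R)+\delta_\ell(R)\bigr)\chi^{R_\ell}+\sum_{j=1}^{\ell}\bigl(w(R)+\delta_{j-1}(R)\bigr)\chi^{I_j(R)}\Bigr).
\]
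By induction, $|\delta_j(R)|\leq w(R)$ for all $j$, so $z'\geq0$.
Fix $v\neq s$, and let $b_j$ be the sum of $w(R)+\delta_j(R)$ over all $R$ for which $R_j$ ends at $v$.
Since $\delta_j(\cK)=\delta_{j-1}(\cK)$ for every level-$j$ class $\cK$, the pieces $I_j(R)$ contribute $b_{j-1}-b_j$ to the net inflow at $v$.
The pieces $R_\ell$ contribute $b_\ell$.
The net inflow is therefore $b_0=b(v)$.

Finally, fix an arc $a$.
If $j\geq1$ and $R_j$ contains an arc, then $R_j$ does not end at $s$.
Its level-$j$ class then has weight at least $2^j$, and so
\[
 |\delta_j(R)|\leq2^{-j}B\,w(R).
\]
The pieces $I_j(R)$ containing $a$ have total $w$-weight less than $2^j$.
Hence the pieces $I_1(R)$ change the load of $a$ by at most $2$, and for each $j=2,\dots,\ell$ the pieces $I_j(R)$ change it by at most $2^j\cdot2^{-(j-1)}B=2B$.
The pieces $R_\ell$ change it by at most $z(a)\cdot2^{-\ell}B\leq2B$.
The sum is at most $2+2\ell B$.
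\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Compute main and side paths by Lemma~\ref{lem:main-paths}.
Apply Lemma~\ref{lem:hubs} with threshold $4$ to the main paths only, and let $H$ be the set of hubs other than $s$.
For $v\in H$, the set $U_v\coloneqq\{t\in U\colon h(M_t)=v\}$ has at least $8$ elements.
Let $z\coloneqq\frac12\sum_t\chi^{\pre(M_t)}$.
By Lemmas~\ref{lem:main-paths} and~\ref{lem:hubs},
\begin{equation}\label{eq:z}
 \tfrac12x-\tfrac92\leq z\leq2^{\ell+1}\qquad\text{and}\qquad y\leq2^\ell.
\end{equation}
We can thus apply Lemma~\ref{lem:spread} twice: to the paths $\pre(M_t)$ with weights $\frac12$, and to the side paths.
Call the resulting matrices $\Gamma_1$ and $\Gamma_2$.
Let $\delta_1^\lambda$ and $\delta_2^\lambda$ be the restrictions of $w^\lambda-w$ to the main and the side paths, respectively.
Consider the linear map
\[
 \lambda\longmapsto\Bigl(\Gamma_1\delta_1^\lambda,\ \ \Gamma_2\delta_2^\lambda,\ \ \bigl(\ell\textstyle\sum_{t\in U_v}\lambda_t\bigr)_{v\in H}\Bigr).
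\]
By~\eqref{eq:weights}, the column of terminal $t$ has $\ell_1$-norm at most $\ell r_t+\ell r_t+\ell\leq2\ell$.
Theorem~\ref{thm:BF} gives $\lambda\in\{-1,1\}^U$ with
\[
 \norm{\Gamma_1\delta_1^\lambda}\leq4\ell,\qquad\norm{\Gamma_2\delta_2^\lambda}\leq4\ell,\qquad\Bigl|\sum_{t\in U_v}\lambda_t\Bigr|\leq4\quad\forall v\in H.
\]

By~\eqref{eq:bounded} and Lemma~\ref{lem:spread}, we obtain flows $z'$ and $y'$ within distance $2+8\ell^2$ of $z$ and $y$, respectively.
The flow $z'$ delivers $b(v)\coloneqq\sum_{t\in U_v}w^\lambda(M_t)$ to each $v\in H$, and $b(v)\coloneqq0$ to all other $v\neq s$.
The flow $y'$ delivers $(1-\lambda_t)r_t$ to each $t\in U$.
Therefore
\[
 \bar x\coloneqq z'+\tau,\qquad\text{where}\qquad\tau\coloneqq y'+\sum_{t\in U}w^\lambda(M_t)\chi^{\suf(M_t)},
\]
is a $d_U$-flow.
Reweighting the suffixes changes each load by less than $4$, so
\[
 \norm{\bar x-x}\leq\tfrac12+4+2(2+8\ell^2).
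\]

Let $v\in H$, and let $g_v$ be the number of good terminals in $U_v$.
Then $g_v\geq(|U_v|-4)/2\geq|U_v|/4$, and consequently $1\leq g_v/2\leq b(v)\leq|U_v|$.
It follows that
\[
 n_v\coloneqq\min\{g_v,\lfloor b(v)\rfloor\}\geq b(v)/4.
\]
Let $S$ consist of $n_v$ good terminals from each $U_v$, and apply Lemma~\ref{lem:connect} to $\bar x=z'+\tau$ with $L_t=\suf(M_t)$ and $\beta=\frac14$.
The result is a partial rounding of $x$ with error at most $16\ell^2+\frac{19}2\leq26\ell^2$.
By~\eqref{eq:z}, we have $z'\geq\frac12x-15\ell^2$, and hence
\[
 f^{\cP}\geq\tfrac18z'-\tfrac12\geq\tfrac1{16}x-3\ell^2.
\]
We conclude that $x'\leq x+26\ell^2-f^{\cP}\leq\frac{15}{16}x+29\ell^2$.
\end{proof}

\section{Applications}\label{sec:applications}

We return to arbitrary demands.
We first iterate the procedures of Section~\ref{sec:approach}, ignoring costs, and then add the cost guarantee.

\subsection{Implications for two-sided error bounds}

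\begin{proposition}\label{prop:two-sided}
There is an absolute constant $C$ for which the following holds.
Given an acyclic SSUF network $G$ and $x\in Q_G$, one can compute in polynomial time an unsplittable flow $\cP$ that uses only arcs with $x(a)>0$ and satisfies
\[
 \norm{f^{\cP}-x}\leq\min\bigl\{48\log(2k),\ C\log^3(2+X)\bigr\}\cdot d_{\max},\qquad\text{where }X=\norm{x}/d_{\max}.
\]
\end{proposition}
\begin{proof}
Delete all arcs with $x(a)=0$.
It suffices to achieve the two bounds separately and to return the better solution.

Suppose first that all demands lie in $(\frac12,1]$.
We repeatedly compute a partial rounding, fix its paths, and continue with the remainder.
The errors of the rounds add up.
For rational input we must also keep the encoding lengths from growing over the rounds.
Let $N$ be a common denominator of the demands. After each round, we replace the remainder by a flow whose entries are multiples of $\gamma=1/(10N)$, using integrality.
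This adds at most $\frac1{10}$ to the error of the round. As all loads are at most $k$, every round then has an input of polynomial size.

For the first bound, use Theorem~\ref{thm:partial} in each round.
At most $(9/10)^ik$ terminals are left after $i$ rounds.
So after at most $1+\log k/\log(10/9)\leq6.6\log(2k)$ rounds no terminal is left, and the remainder is zero because the graph is acyclic.
The total error is at most
\begin{equation}\label{eq:class-k}
 3.6\cdot6.6\log(2k)\leq24\log(2k).
\end{equation}

For the second bound, let $Y$ denote the largest load of the current remainder.
As long as $Y>2^{20}$, use Theorem~\ref{thm:uniform} with $\ell=\lceil\log Y\rceil$.
Since $960\ell^2\leq2^{\ell-1}<Y$ for $\ell\geq20$, the largest load of the next remainder is at most
\[
 \tfrac{15}{16}Y+30\ell^2\leq\tfrac{31}{32}Y.
\]
Once $Y\leq2^{20}$, route all remaining terminals along the main paths from Lemma~\ref{lem:main-paths}.
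They put a load of at most $2Y+1$ on any arc, so this last step has constant error.
There are $O(\log(2+\norm{x}))$ rounds, and $\norm{x}\leq k$. The total error is
\begin{equation}\label{eq:class-X}
 O\bigl(\log^3(2+\norm{x})\bigr).
\end{equation}

For general demands, let $D_j\coloneqq2^{-j}d_{\max}$ and $T_j\coloneqq\{t\in T\colon D_j/2<d_t\leq D_j\}$ for $j\geq0$.
Decompose $x=\sum_jx_j$, where $x_j$ is a $d_{T_j}$-flow, and treat each nonempty class $T_j$ as above after dividing by $D_j$.
By~\eqref{eq:class-k}, the first method has total error at most $\sum_jD_j\cdot24\log(2k)\leq48\log(2k)\,d_{\max}$.
Since $\norm{x_j/D_j}\leq2^jX$, by~\eqref{eq:class-X} the second method has total error
\[
 \sum_{j\geq0}D_j\cdot O\bigl((j+\log(2+X))^3\bigr)=O\bigl(\log^3(2+X)\bigr)\cdot d_{\max}.\qedhere
\]
\end{proof}

\subsection{Implications for cost flows}

The following lemma is the reduction of Swamy, Traub, Vargas Koch, and Zenklusen~\cite[Theorem~2.2]{STVZ26}, specialized to flows.
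We state it for the single point at which the rounding algorithm is called, because our second error bound depends on that point.
For completeness we include their argument.

\begin{lemma}[\cite{STVZ26}]\label{lem:cost}
Let $x\in Q_G$, $c\in\R^A$, and $E\geq0$, and let $y^*$ minimize $c^Ty$ over $\{y\in Q_G\colon\norm{y-x}\leq E\}$.
Suppose that $f\in Q_G$ vanishes wherever $y^*$ does and that $\norm{f-y^*}\leq E$.
Then $c^Tf\leq c^Tx$ and $\norm{f-x}\leq2E$.
\end{lemma}
\begin{proof}
The second claim is the triangle inequality.
For the first, let $\hat y\coloneqq y^*+\eta(x-f)$ with $\eta\in(0,1]$.
This vector satisfies the flow conservation constraints.
It is nonnegative for small $\eta$, because $f$ vanishes wherever $y^*$ does.
Moreover, $\hat y-x=(1-\eta)(y^*-x)+\eta(y^*-f)$, so $\norm{\hat y-x}\leq E$.
The optimality of $y^*$ now gives $c^T(x-f)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
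Let $E\coloneqq\lceil48\log(2k)\rceil\, d_{\max}\leq50\log(2k)\,d_{\max}$.
Compute $y^*$ as in Lemma~\ref{lem:cost} by linear programming, and apply Proposition~\ref{prop:two-sided} to $y^*$.
The resulting vector $f^{\cP}$ satisfies the assumptions of Lemma~\ref{lem:cost}, which gives both claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:load}]
With $C$ from Proposition~\ref{prop:two-sided}, fix a positive integer $C'$ such that
\[
 C\bigl(3+\log(1+C')\bigr)^3\leq C'.
\]
Let $L\coloneqq\lceil\log(2+X)\rceil$ and $E\coloneqq C'L^3d_{\max}$, and compute $y^*$ as in Lemma~\ref{lem:cost}.
Then
\[
 2+\norm{y^*}/d_{\max}\leq2^L+C'L^3\leq(1+C')\,8^L.
\]
Hence Proposition~\ref{prop:two-sided} rounds $y^*$ with error at most $C(3L+\log(1+C'))^3d_{\max}\leq E$, and Lemma~\ref{lem:cost} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
Let $F$ be the finite set of load vectors of unsplittable flows that satisfy the smaller of the error bounds in Theorems~\ref{thm:main} and~\ref{thm:load}; neither bound depends on $c$.
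If $x$ were not in the convex hull of $F$, there would be $c\in\R^A$ with $c^Tf>c^Tx$ for all $f\in F$, contradicting the corresponding theorem.
\end{proof}

We close with what we have not proved.
Conjecture~\ref{conj:weak} remains open, and we know of no lower bound that grows with $k$.
The factor $\log k$ in Theorem~\ref{thm:main} is the number of rounds, each of which has constant error.
Improving it to $o(\sqrt{\log k})$ would also improve on the bound that~\cite{Ban12} gives for the weighted carpool problem.
A more modest goal is an arc-by-arc version of Theorem~\ref{thm:load}, with $x(a)/d_{\max}$ in place of $X$.
Our proof does not give this, because a lightly loaded arc can incur a new error in every round.

\end{document}
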